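\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{construction}[thm]{Construction}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\fX}{\mathfrak X}\newcommand{\fT}{\mathfrak T}
\newcommand{\fU}{\mathfrak U}\newcommand{\fY}{\mathfrak Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}\newcommand{\cR}{\mathcal R}
\newcommand{\Op}{\widehat{\mathcal O}_X^+}
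\newcommand{\Spf}{\operatorname{Spf}}\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rep}{\mathrm{Rep}^{\pi}}\newcommand{\HIG}{\mathrm{HIG}}
\newcommand{\RG}{\mathrm R\Gamma}\newcommand{\Le}{\mathrm L\eta}
\newcommand{\et}{\mathrm{\acute et}}\newcommand{\proet}{\mathrm{pro\acute et}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}
\title{Integral $p$-adic non-abelian Hodge theory\\ for arbitrary Higgs fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a smooth proper variety of any dimension over a number field, and a rank. For almost all primes $p$, we establish an integral $p$-adic Simpson correspondence on every fibre of the Hitchin map, with no smallness or nilpotence condition on the Higgs field. The other side consists of the $\Op$-representations that are locally trivial modulo $\zeta_p-1$. The correspondence identifies the Higgs complex with $\Le_{\zeta_p-1}\mathrm R\nu_*$ in all degrees, and it reduces to a correspondence between Higgs bundles and flat connections in characteristic $p$. For the proof we construct a gerbe on the formal cotangent bundle of any smooth $p$-adic formal scheme over $\cO_C$. It lifts the Azumaya algebra of differential operators, and we give a criterion for it to split on proper subschemes.
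\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, and let $C$ be the completed algebraic closure of $W(k)[1/p]$. A smooth formal scheme $\fX$ over $\cO_C$ carries two non-abelian Hodge theories. On the generic fibre $X$, Faltings \cite{Fal} and Abbes--Gros--Tsuji \cite{AGT} relate small Higgs bundles to generalised representations. On the special fibre, Ogus--Vologodsky \cite{OV} relate nilpotent Higgs bundles to flat connections.

For proper $X$, Heuer \cite{Heu} removed smallness from the first theory, with $p$ inverted. Bhatt and Zhang interpret this through a ``Simpson gerbe'' on the rigid cotangent bundle; see \cite{Bha26}. In the second theory, nilpotence has been removed for curves \cite{BB,CZ,Groe} and abelian varieties \cite{Hao}. This is done by splitting the Azumaya algebra of \cite{BMR} on spectral varieties, which is not always possible in higher dimension \cite{Zha}.

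A theory over $\cO_C$ should contain both. Min and Wang \cite{MW} constructed an integral correspondence for small objects and compared its cohomology with a d\'ecalage in degrees $\le1$. They name the relation with the mod $p$ theory as one of their main motivations. Prismatic methods reach topologically nilpotent Higgs fields \cite{Tia,MT,AHLB,Tsu}, and the related stacks also explain the mod $p$ theory \cite{Ter,Bha26}. These conditions are severe from an arithmetic point of view. A non-nilpotent Higgs bundle over a number field is integral at almost every prime, but topologically nilpotent at only finitely many. The aim of this paper is an integral correspondence, in every dimension, that asks nothing of the Higgs field beyond integrality.

\subsection{Main results}
\subsubsection{The correspondence}

Put $\pi=\zeta_p-1$. A \textbf{$\pi$-trivial representation} is a finite locally free $\Op$-module $\cL$ on $X_\proet$ such that $\cL/\pi$ is free Zariski locally on $\fX$. These form a category $\Rep(\fX)$. In \S\ref{S2} we attach to each $\cL$ two canonical objects:
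\begin{itemize}
\item a Higgs field $\theta_\cL:\cL\to\cL\otimes\Omega^1_\fX$, given in toric coordinates by $\theta_i=-\pi^{-1}\log\gamma_i$;
\item a flat bundle $\overline\cL$ of the same rank on the smooth $k$-scheme $X_0$ whose Frobenius twist is $\fX_k$.
\end{itemize}
In this normalisation, the small objects of \cite{MW} have $\theta_i$ divisible by $\pi p^\epsilon$ for some $\epsilon>0$.

Let $\fT$ be the $p$-adic completion of the cotangent bundle of $\fX$. A Higgs bundle or a $\pi$-trivial representation of rank $r$ has a characteristic polynomial
\[a\in A_r(\fX)=\textstyle\bigoplus_{i=1}^rH^0(\fX,\Sym^i\Omega^1_\fX).\]
Let $y$ be the tautological $1$-form. Define $\Sigma_a\subset\fT$ by the equation $y^r+a_1y^{r-1}+\dots+a_r=0$ in $\Sym^r\Omega^1$, followed by killing $p$-power torsion. It is finite over $\fX$. By Cayley--Hamilton, every object with characteristic polynomial $a$ is supported on $\Sigma_a$, that is, killed by its ideal. Write $\HIG_a(\fX)$ and $\Rep_a(\fX)$ for the categories of Higgs bundles and $\pi$-trivial representations, of any rank, supported on $\Sigma_a$.

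\begin{thm}\label{main}
Let $\cX$ be a smooth proper scheme over $\Lambda=\cO_F[1/n]$, where $F$ is a number field, and let $r\ge1$. The following holds for all but finitely many primes $p$. Let $\fX$ be the $p$-adic completion of $\cX\otimes_\Lambda\cO_C$, for any map $\Lambda\to\cO_C$. Then for every $a\in A_r(\fX)$ there is an $\cO_C$-linear equivalence
\[\Rep_a(\fX)\simeq\HIG_a(\fX),\qquad\cL\mapsto(\cH,\theta),\]
with the following properties.
\begin{enumerate}
\item[(1)] It preserves ranks and characteristic polynomials.
\item[(2)] There is a splitting module $\overline P$ for the Azumaya algebra $\mathcal D_{X_0}$ on $\Sigma_{a,k}$ such that $\overline\cL\cong\overline P\otimes_{\cO_{\Sigma_{a,k}}}\cH_k$, naturally in $\cL$.
\item[(3)] There is a natural isomorphism $\HIG(\cH,\theta)\simeq\Le_{\pi}\mathrm R\nu_*\cL$ in $D(\fX_\et)$.
\end{enumerate}
The same conclusions hold for every $p$ and $r$ if $\fX$ is a liftable smooth proper formal scheme such that all $H^2(\fX,\Sym^mT_\fX)$ are torsion free. This includes curves and abelian schemes.
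\end{thm}

Thus every Higgs bundle of rank $r$ on $\fX$ comes from an integral representation, and the whole Higgs complex can be read off from that representation.

\begin{rmk}
The equivalence depends on a choice, and two choices differ by a line bundle on $\Sigma_a$. As in \cite{CZ,Groe,HX}, the statement is local over the Hitchin base. We do not prove that the choices can be made compatibly for all $a$, as they can after inverting $p$ \cite{Heu}. Nor do we give a numerical bound for the exceptional primes.
\end{rmk}

\subsubsection{The integral Simpson gerbe}

Theorem \ref{main} comes from a canonical twisted correspondence. It holds for all $p$ and needs neither properness nor a lifting. Let $i:\fX\to\fT$ be the zero section.

\begin{thm}[Theorems \ref{gerbe} and \ref{coh}]\label{introgerbe}
Let $\fX$ be smooth of dimension $d$ over $\cO_C$. There is a canonical $\mathbb G_m$-gerbe $\cG$ on $\fT$, split along $i$, with the following properties.
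\begin{enumerate}
\item[(1)] Its class is additive along the fibres of $\fT\to\fX$.
\item[(2)] There is an equivalence $\cL\mapsto\cF_\cL$ from $\Rep(\fX)$ to the category of $\cG$-twisted Higgs bundles.
\item[(3)] The special fibre of $\cG$ is the gerbe of splittings of $\mathcal D_{X_0}$, and $\cF_\cL\otimes k$ corresponds to $\overline\cL$.
\item[(4)] One has $\Le_\pi\mathrm R\nu_*\cL\simeq\mathrm Li^*\cF_\cL\otimes\Omega^d_\fX[-d]$.
\end{enumerate}
\end{thm}

The global step is the following criterion for removing the twist.

\begin{thm}[Theorem \ref{split}]
Assume that $\fX$ is proper and liftable. Let $\Sigma\subset\fT$ be closed, finite over $\fX$ and flat over $\cO_C$. If $\Sigma\to\fT$ factors through a $p$-adic formal scheme $\fY$ with $H^2(\fY,\cO)$ torsion free, then $\cG$ splits on $\Sigma$.
\end{thm}

To prove it, we scale $\Sigma$ by a parameter $\lambda$. Additivity forces each obstruction to a splitting over $\cO_C[[\lambda]]$ to be torsion, so it vanishes on $\fY$. Properness spreads the formal splitting to all $\lambda\in\cO_C$ outside finitely many residue classes, and additivity then reaches $\lambda=1$. For Theorem \ref{main} we take for $\fY$ a universal spectral scheme. Its cohomology is finite over a finitely generated ring, so it has torsion at only finitely many primes, whatever torsion its fibres have.

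\begin{rmk}
The local ingredients have precedents. The $q$-Weyl algebra at $q=\zeta_p$ was used as a local lift of the mod $p$ theory by Gros, Le Stum and Quir\'os \cite{GL,Gros}. Proposition \ref{decomp} is a variant of the descent theorem of Morrow--Tsuji \cite{MT}. The field $\theta_\cL$ is an integral form of the geometric Sen operator \cite{RC}. Defining a gerbe by line bundles with prescribed $p$-curvature or Higgs field follows \cite[\S4]{OV} and \cite{BB,Heu,Bha26}. The group structure on such line bundles is also exploited in \cite{OV,Heu}. We expect $\cG$ to be related to the sheared prismatization announced in \cite{Bha26}, which we do not use.
\end{rmk}

\subsection{Organization}
In \S\ref{S2} we describe $\pi$-trivial representations in coordinates. The gerbe is constructed in \S\ref{S3} and split in \S\ref{S4}, which gives the correspondence. Cohomology is treated in \S\ref{S5}.

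\subsection{Notations}
Let $\fm\subset\cO_C$ be the maximal ideal. A bar or a subscript $k$ denotes reduction modulo $\fm$. We fix compatible roots of unity $\zeta_{p^n}$ and use them to trivialise all Tate and Breuil--Kisin twists. Put $\varpi=\zeta_{p^2}-1$, so that $\varpi^2\mid\pi$.

Throughout, $\fX$ is smooth, separated and quasi-compact of dimension $d$, and $\nu:X_\proet\to\fX_\et$ is the projection. We call $\fX$ \textbf{liftable} if it has a smooth lifting to $A_{\inf}/\xi^2$. The ideal of the zero section of $\fT$ is $I$, and $\HIG(\cH,\theta)$ is the complex $(\cH\otimes\Omega^\bullet_\fX,\theta)$.

A module over a $p$-complete torsion free ring is \textbf{completely flat} if it is $p$-complete, torsion free and flat modulo $p$. We use the standard facts on algebras of topologically finite presentation over $\cO_C$ \cite[\S\S7.3, 8.1]{Bos}. They are coherent, finite torsion free modules are finitely presented, finitely presented modules are $p$-complete, and flatness can be tested modulo powers of $p$.

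\section{$\pi$-trivial representations}\label{S2}
\subsection{The algebra of $q$-difference operators}

\begin{convention}
An affine $\fU=\Spf R$ \'etale over $\fX$ is \textbf{small} if it has a chart, that is, an \'etale map $\Box:\cO_C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle\to R$. Small opens cover $\fX$ \cite[Lem.~4.9]{Bha18}. Let $U_\infty\to U$ be the associated perfectoid cover of the generic fibre, with $R_\infty=\Op(U_\infty)$ and Galois group $\Gamma=\bigoplus\mathbb Z_p\gamma_i$. Here $\gamma_i$ multiplies $T_i^{1/p^n}$ by $\zeta_{p^n}$ and fixes the roots of the other coordinates. Put $t_i=T_i^{1/p}$ and $R_1=R[t_1,\dots,t_d]$. Then $\Gamma$ acts trivially on $R_1/\pi$, and
\[R_\infty=R_1\oplus R^\perp,\qquad R^\perp=\widehat{\textstyle\bigoplus}_{\alpha\ne0}R_1T^\alpha,\qquad\alpha\in(\mathbb Z[1/p]\cap[0,1/p))^d.\]
For each $\alpha\neq0$, some $\gamma_i$ multiplies $T^\alpha$ by a root of unity $\zeta$ with $\zeta-1\mid\varpi$.
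\end{convention}

In the skew polynomial ring $R_1[1/p][\gamma_1,\dots,\gamma_d]$ put $\nabla_i=(\gamma_i-1)/\pi$ and $\partial_i=t_i^{-1}\nabla_i$. Let $D$ be the $p$-adic completion of the subring generated by $R_1$ and the $\partial_i$.

\begin{lem}\label{azumaya}
The elements $\theta_i=-(p\pi)^{-1}\log(\gamma_i^p)$ are well defined and central in $D$, and $\theta_i\equiv T_i\partial_i^p \pmod\pi$. The ring $D/\pi$ is the ring of crystalline differential operators of $R_1/\pi$. The ring $D$ is Azumaya of degree $p^d$ over $Z=R\langle\theta_1,\dots,\theta_d\rangle$.
\end{lem}
\begin{proof}
The element $\partial_i$ commutes with $R$, with the other $\partial_j$ and with the other $t_j$. Also $\partial_it_i=\zeta_pt_i\partial_i+1$. The monomials in the $\partial_i$ form a topological $R_1$-basis, so this describes $D/\pi$.

By induction $(t_i^{-1}(\gamma_i-1))^n=t_i^{-n}\prod_{j=0}^{n-1}(\zeta_p^{-j}\gamma_i-1)$. For $n=p$ this gives
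\[\gamma_i^p=1+(-1)^{p-1}\pi^pT_i\partial_i^p.\]
So $\partial_i^p$ is central. Expanding the logarithm and using $(-1)^p\pi^{p-1}/p\equiv1\pmod\pi$ gives the claims on $\theta_i$. Hence $Z=R\langle\partial_1^p,\dots,\partial_d^p\rangle$, and $D$ is free of rank $p^{2d}$ over $Z$. It is Azumaya because $\overline D$ is \cite[Thm.~2.2.3]{BMR}.
\end{proof}

Call a $D$-module \textbf{admissible} if it is completely flat over $R_1$. This is the same as a completely flat $R_1$-module with a continuous semilinear $\Gamma$-action that is trivial modulo $\pi$. The $\theta_i$ are additive for tensor products over $R_1$.

Below, $B$ always denotes a $p$-adically smooth $R$-algebra with trivial $\Gamma$-action, and $B_1=B\otimes_RR_1$.

\begin{exam}\label{PBox}
Let $B_\Box=R\langle x_1,\dots,x_d\rangle$. Let $P_\Box$ be the free $(B_\Box)_1$-module on one generator, which $\gamma_i$ multiplies by $1+\pi x_i$. Then $\theta_i$ acts by
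\[-\pi^{-1}\log(1+\pi x_i)\equiv x_i^p-x_i\pmod\pi.\]
This makes $B_\Box$ a finite \'etale cover of $Z$.
\end{exam}

\subsection{Decompletion}

Let $M$ be admissible. Consider the presheaf $V\mapsto M\widehat\otimes_{R_1}\Op(V)$ on affinoid perfectoids over $U_\infty$. Its \v Cech complexes are almost exact, by flatness and \cite[Lem.~4.10]{Sch}. Its restriction map along a cover is injective modulo $p$, so has torsion free cokernel. It is therefore a sheaf, with almost zero higher cohomology on each $V$. The $\Gamma$-action descends it to an $\Op$-module $\cL(M)$ on $U_\proet$.

For a completely flat $R$-module $E$, put $\widehat E=\cL(E\otimes_RR_1)$. This is the sheaf $V\mapsto E\widehat\otimes_R\Op(V)$, so it does not depend on the chart. Let $\Rep(B)$ be the category of finite locally free $\widehat B$-modules $\cL$ such that $\cL/\pi$ is free. It does not depend on the chart either.

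\begin{prop}\label{decomp}
\begin{enumerate}
\item[(1)] The functor $M\mapsto\cL(M)$ from admissible $D$-modules to $\Op$-modules is fully faithful.
\item[(2)] It identifies $\Rep(B)$ with the category of finite free $B_1$-modules with a $B$-linear action of $D$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A map $\cL(M)\to\cL(M')$ is a $\Gamma$-equivariant $R_1$-linear map $M\to M'\widehat\otimes_{R_1}R_\infty$. Let $f:M\to M'$ be its coefficient of $T^\alpha$, where $\alpha\ne0$. For suitable $i$ we have $f\gamma_i=\zeta\gamma_if$ with $\zeta-1\mid\varpi$. That is,
\[(\zeta-1)f=\pi(f\nabla_i-\zeta\nabla_if).\]
So $f$ is infinitely divisible by $\pi/\varpi$, and $f=0$.

(2) Such modules clearly give objects of $\Rep(B)$. Conversely let $\cL\in\Rep(B)$ have rank $r$, and choose $\pi'$ with $|\pi|<|\pi'|<|\varpi|$. The sheaves $\cL/\pi^n$ are almost acyclic on $U_\infty$, and $\cL$ is almost their derived limit. So $H^1(U_\infty,\cL)$ is almost zero. Hence a basis of $\cL/\pi$ over $U$, once reduced modulo $\pi'$, lifts to $\cL(U_\infty)$. The lift is a basis of $\cL|_{U_\infty}$. On it $\Gamma$ acts by a continuous cocycle
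\[c:\Gamma\to1+\pi'\mathrm M_r(B\widehat\otimes_RR_\infty).\]

Write $c=c^0+c^\perp$ according to $R_\infty=R_1\oplus R^\perp$. Suppose that $c^\perp$ is divisible by some $\kappa\in\pi'\cO_C$. Then $c^\perp/\kappa$ is an additive cocycle with values in $\mathrm M_r(B\widehat\otimes R^\perp)/\pi'$. On each summand of this module some $\gamma_i-1$ is a scalar dividing $\varpi$, so its $H^1$ is killed by $\varpi$. Thus there is a matrix $b$ divisible by $\kappa/\varpi$ with $c^\perp(g)\equiv(g-1)b$ modulo $\kappa\pi'/\varpi$. It follows that
\[(1-b)^{-1}c(g)\,g(1-b)\equiv c^0(g)\pmod{\kappa\pi'/\varpi}.\]
Iterating, we reach a basis with $c^\perp=0$. Let $M$ be its $B_1$-span, so that $(g-1)M\subset\pi'M$ for all $g\in\Gamma$.

The argument of (1) works with $\pi'$ in place of $\pi$. It shows that $M\subset\cL(U_\infty)$ is independent of all choices, including $\pi'$. Since $B_1$ is topologically free over $\cO_C$ \cite[Lem.~8.10]{BMS}, we have $\bigcap_{\pi'}\pi'M=\pi M$. So $M$ is a $D$-module and $\cL=\cL(M)$.
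\end{proof}

This equivalence respects tensor products, change of $B$ and localisation on $\fU$. By Zariski gluing, $\Rep(\fU)$ is the category of $D$-modules that are finite projective over $R_1$.

\subsection{The Higgs field and the reduction}

A lifting of $\fX$ defines the integral Faltings extension
\[0\to\Op\to\cE\to\Op\otimes\Omega^1_\fX\to0\]
of \cite{Wan}. By \cite[Lem.~2.5]{MW}, in every chart $\cE(U_\infty)$ has a basis $1,z_1,\dots,z_d$ with $z_j\mapsto\dlog T_j$ and $\gamma_iz_j=z_j+\pi\delta_{ij}$. So $\cE$ is $\pi$-trivial, and
\begin{equation}\label{falt}\theta_i(1)=0,\qquad\theta_i(z_j)=-\delta_{ij}.\end{equation}

\begin{prop}\label{higgs}
For $\cL\in\Rep(B)$, the map $\theta_\cL=\sum\theta_i\otimes\dlog T_i:\cL\to\cL\otimes\Omega^1_R$ is independent of the chart.
\end{prop}
\begin{proof}
Let $\theta_j'$ be one of the operators of a second chart. By Proposition \ref{decomp} for that chart, it acts on the objects of every $\Rep(B)$ and commutes with all $\Op$-linear maps between them. Now $\cL(D)\in\Rep(Z)$ has endomorphism ring $D^{\rm op}$. So $\theta'_j$ acts on it by a central element $z(\theta)\in Z$. Using the maps $D\to M$, we see that $\theta_j'$ acts by $z(\theta)$ on every object.

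Additivity of both sets of operators on $P_\Box^{\otimes2}$ gives $z(2\theta)=2z(\theta)$. As $Z$ is torsion free, $z$ is an $R$-linear form in the $\theta_i$. By \eqref{falt}, such a form is determined by its action on the Faltings extension of a lifting of $\fU$. There both charts give minus the composite $\cE\to\Op\otimes\Omega^1\to\cE\otimes\Omega^1$.
\end{proof}

From now on we identify $\Spf Z$ with $\fT|_\fU$ by $y=\sum\theta_i\dlog T_i$. Note that $\overline R_1=\overline R^{1/p}$ is the coordinate ring of the corresponding open of $X_0$.

\begin{prop}\label{red}
Suppose that an $\Op$-module $\cL$ is of the form $\cL(M)$ in every chart. Then the $\overline D$-module $\overline\cL:=\overline M$ is a module with flat connection on $\overline R^{1/p}$ that is independent of the chart. Its $p$-curvature is the reduction of $\sum\theta_i\otimes\dlog T_i$.
\end{prop}
\begin{proof}
The last assertion is Lemma \ref{azumaya}. The map $\overline M\to H^0(U,\cL/\fm\cL)$ is injective, because $M$ is a direct summand of $\cL(U_\infty)$. We claim that its image equals that of $H^0(U,\cL/\pi)$. With $\pi'$ as above, a section of $\cL/\pi$ is represented modulo $\pi'$ by some $x\in\cL(U_\infty)$ with all $(\gamma_i-1)x$ divisible by $\pi'$. The $R^\perp$-component of $x$ is then divisible by $\pi'/\varpi$, which proves the claim. So the underlying $\overline R^{1/p}$-module is intrinsic and functorial in $\cL$.

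Consider the connection defined by a second chart, first for $M=D$. It commutes with right multiplications. So $\partial/\partial t_i$ acts as left multiplication by $\partial_i+u$, where $u\in\overline D$ commutes with $\overline R_1$. Thus $u\in\overline R_1[\theta_1,\dots,\theta_d]$.

The two connections have the same $p$-curvature, by Proposition \ref{higgs}. Jacobson's formula gives $u^p+(\partial/\partial t_i)^{p-1}u=0$, and comparing degrees in $\theta$ shows that $u\in\overline R_1$. For $M=R_1$ the section $1$ is horizontal in both charts, so the map $D\to R_1$ shows that $u=0$. The general case follows by using the maps $D\to M$.
\end{proof}

\section{The integral Simpson gerbe}\label{S3}

A section of a $\mathbb G_m$-gerbe is called a \textbf{splitting}. A \textbf{twisted sheaf} $\cF$ assigns an $\cO$-module $\cF(\cP)$ to each local splitting $\cP$, compatibly with restriction, in such a way that $\cF(\cP\otimes L)=\cF(\cP)\otimes L^{-1}$ for line bundles $L$.

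\begin{construction}
Let $\fY$ be smooth over $\fX$ and let $f:\fY\to\fT$ be an $\fX$-morphism. To each affine $\Spf B$, \'etale over $\fY$ and lying over a small $\fU$, attach the groupoid of rank one objects $\cP\in\Rep(B)$ with $\theta_\cP=f^*y$. Let $\cG_f$ be the associated stack on $\fY_\et$, and put $\cG=\cG_{\rm id}$.

In a chart, $\cP$ is a $D\otimes_ZB$-module $P$ that is free of rank one over $B_1$. It has rank $p^d$ over $B$, so it is a splitting module. Conversely, a splitting module is projective over $D\otimes_ZB$, hence over $B_1$. It is locally free of rank one over $B_1$, since $\Spf B_1\to\Spf B$ is a homeomorphism of degree $p^d$. Thus over $\fU$ the stack $\cG_f$ is the gerbe of splittings of $f^*D$. In particular $\cG$ is a $\mathbb G_m$-gerbe, and change of coefficients gives $f^*\cG\simeq\cG_f$. The object $\Op$ splits $i^*\cG$.
\end{construction}

\begin{dfn}
A \textbf{twisted Higgs bundle} is a coherent $\cG$-twisted sheaf on $\fT$ that is flat over $\fX$ and supported on a closed formal subscheme finite over $\fX$.
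\end{dfn}

\begin{thm}\label{gerbe}
\begin{enumerate}
\item[(1)] For any $p$-adic formal $\fX$-scheme $\fY$ and $\fX$-morphisms $f,g:\fY\to\fT$, we have $(f+g)^*[\cG]=f^*[\cG]+g^*[\cG]$.
\item[(2)] There is a canonical equivalence $\cL\mapsto\cF_\cL$ from $\Rep(\fX)$ to twisted Higgs bundles. It takes $\theta_\cL$ to multiplication by $y$.
\item[(3)] The gerbe $\cG|_{\fT_k}$ is that of splittings of $\mathcal D_{X_0}$, and $\cF_\cL\otimes k$ corresponds to $\overline\cL$.
\item[(4)] If $\fX$ is liftable, then $\cG$ splits on $V(I^2)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) It suffices to treat the projections from $\fT\times_\fX\fT$. There the tensor product $\cG_f\times\cG_g\to\cG_{f+g}$ gives the claim.

(2) Let $\cL=\cL(M)$ on $\fU$. Let $\cP=\cL(P)$ be of rank one in $\Rep(B)$, and assume that its Higgs field defines a flat map $Z\to B$. Put $P^\vee=\Hom_B(P,B)$ and $E_0=P^\vee\otimes_DM$. By Morita theory,
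\begin{equation}\label{morita}R_1\otimes_RE_0\cong P\otimes_BE_0\cong M\otimes_ZB.\end{equation}
So $E_0$ is flat over $R$. For every $B$-module $E$ that is completely flat over $R$, Proposition \ref{decomp}(1) gives
\[\Hom_{\Op}(\cL,\cP\otimes_{\widehat B}\widehat E)=\Hom_D(M,P\otimes_BE)=\Hom_B(E_0,E).\]
The left side involves no chart. Therefore $\cF_\cL(\cP):=E_0$ and the universal map
\begin{equation}\label{univ}\cL\to\cP\otimes_{\widehat B}\widehat{E_0}\end{equation}
are intrinsic. The formula for $E_0$ shows that they commute with change of $B$ and define a twisted sheaf $\cF_\cL$.

Over $\fU$, this functor is the Morita equivalence between finitely presented $D$-modules and coherent twisted sheaves. It preserves annihilators in $Z$, so $M$ is finite over $R_1$ exactly when the support is finite over $\fU$. By \eqref{morita} for $P_\Box$, the module $M$ is flat over $R_1$ exactly when the twisted sheaf is flat over $R$. This proves (2) over $\fU$, and both sides are Zariski stacks.

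(3) By Proposition \ref{red}, $\cP\mapsto\overline\cP$ is a globally defined functor to splitting modules of $\mathcal D_{X_0}$. It identifies the two gerbes. The reduction of \eqref{univ} is intrinsic, and it identifies $\overline{E_0}$ with $\overline P^\vee\otimes_{\overline D}\overline M$.

(4) By \eqref{falt}, the $D$-module of $\cE^\vee$ is free of rank one over $R_1\otimes_RZ/I^2$. So $\cF_{\cE^\vee}$ is a twisted line bundle on $V(I^2)$.
\end{proof}

\begin{cor}\label{untwist}
Let $\Sigma\subset\fT$ be closed, finite over $\fX$ and flat over $\cO_C$, and let $\cP$ split $\cG$ on $\Sigma$. Then $\cL\mapsto\cH=\cF_\cL(\cP)$ is an equivalence between $\pi$-trivial representations and Higgs bundles supported on $\Sigma$. It preserves ranks and characteristic polynomials, and $\overline\cL\cong\overline\cP\otimes_{\cO_{\Sigma_k}}\cH_k$.
\end{cor}
\begin{proof}
Apply Theorem \ref{gerbe}(2) and (3). Locally on $\fX$ the splitting module is free of rank one over $R_1\otimes_R\cO_\Sigma$. So $M\cong R_1\otimes_R\cH$, compatibly with the $\theta_i$.
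\end{proof}

\section{The integral $p$-adic Simpson correspondence}\label{S4}

\begin{thm}\label{split}
Let $\fX$ be proper and liftable. Let $\Sigma\subset\fT$ be closed, finite over $\fX$ and flat over $\cO_C$. Suppose that the inclusion factors through a morphism $f:\fY\to\fT$ of $p$-adic formal schemes with $H^2(\fY_\et,\cO)$ torsion free. Then $\cG$ splits on $\Sigma$.
\end{thm}

We write $\lambda f$ for $f$ followed by fibrewise multiplication by $\lambda$. We also write $f$ for the inclusion of $\Sigma$.

\subsection{Formal splittings}

\begin{lem}\label{formal}
The gerbes $(\lambda f)^*\cG$ on $\fY_n=\fY\otimes\mathbb Z[\lambda]/\lambda^n$, for $n\ge1$, admit compatible splittings.
\end{lem}
\begin{proof}
Let $G_n=(\cO_\fY[\lambda]/\lambda^n)^\times$, and let $c_n\in H^2(\fY_\et,G_n)$ be the class of the gerbe. The map $x\mapsto1+x\lambda^n$ gives an exact sequence
\[0\to\cO_\fY\to G_{n+1}\to G_n\to0.\]
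Send $u\in G_{n+1}$ to the coefficient of $\lambda^n$ in $\lambda u^{-1}\,du/d\lambda$. This is a homomorphism to $\cO_\fY$ that restricts to multiplication by $n$. So the boundary map $H^1(G_n)\to H^2(\cO)$ is killed by $n$, and therefore vanishes. Consequently line bundles on $\fY_n$ lift to $\fY_{n+1}$, and $H^2(\cO)$ injects into $H^2(G_{n+1})$.

By Theorem \ref{gerbe}(4), $c_1=c_2=0$. Suppose that $c_n=0$ for some $n\ge2$, so that $c_{n+1}\in H^2(\cO)$. The substitution $\lambda\mapsto2\lambda$ acts on this subgroup by $2^n$. By Theorem \ref{gerbe}(1) it sends $c_{n+1}$ to $2c_{n+1}$. Hence $(2^n-2)c_{n+1}=0$, and so $c_{n+1}=0$.

Two splittings on $\fY_n$ differ by a line bundle. Since line bundles lift, every splitting on $\fY_n$ lifts to $\fY_{n+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{split}}

We use three known results.
\begin{enumerate}
\item[(a)] The Weil restriction of a $\mathbb G_m$-gerbe along a proper flat morphism of finite presentation is an algebraic stack locally of finite presentation \cite[Thm.~1.3]{HR}.
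\item[(b)] A smooth morphism from an affine scheme to an algebraic stack lifts to a smooth morphism from an affine scheme to any first order thickening of the stack \cite[Tag 0CKI]{SP}.
\item[(c)] The image of a flat morphism of affinoid spaces is a finite union of affinoid subdomains \cite[Cor.~5.11]{BL}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{split}]
Let $\mathcal S_m$ be the stack that sends a $(\cO_C/p^m)[\lambda]$-scheme $S$ to the groupoid of splittings of $(\lambda f)^*\cG$ on $\Sigma\times_{\cO_C}S$. By (a), it is algebraic and locally of finite presentation. Pulling back the splittings of Lemma \ref{formal} to $\Sigma$ gives compatible points
\[s_m\in\mathcal S_m\big(\cO_C[\lambda]/(p^m,\lambda^m)\big).\]

The ring $\cO_C/p$ is strictly henselian, so $s_1$ lifts to some smooth affine chart $\Spec Q_1\to\mathcal S_1$. By (b), this chart lifts to compatible smooth charts $\Spec Q_m\to\mathcal S_m$. By smoothness, the $s_m$ lift compatibly to them. So $Q=\varprojlim Q_m$ is topologically of finite type over $\cO_C\langle\lambda\rangle$, and we have an $\cO_C\langle\lambda\rangle$-algebra map
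\[s:Q\to\cO_C[[\lambda]].\]

The affinoid algebra $Q'=s(Q)[1/p]$ is a domain containing the principal ideal domain $C\langle\lambda\rangle$, hence is flat over it. By (c), the image $W$ of $\operatorname{Sp}Q'$ in the closed unit disc is a finite union of connected affinoids. Each of them is a closed disc with finitely many open discs removed \cite[\S9.7.2]{BGR}.

Evaluation of power series shows that $W$ contains every $\lambda_0$ with $|\lambda_0|<1$. So one of these affinoids contains a sequence of points whose absolute values strictly increase to $1$. Its outer disc must be the whole closed unit disc. Therefore $W$ contains all but finitely many residue classes.

A point $\lambda_0\in W$ gives a map $Q\to\cO_C$ with $\lambda\mapsto\lambda_0$. This gives compatible splittings of $(\lambda_0f)^*\cG$ modulo every $p^m$, that is, a splitting on $\Sigma$. As $k$ is infinite, we can choose $\lambda_0$ so that both $\lambda_0$ and $1-\lambda_0$ lie in $W$. By Theorem \ref{gerbe}(1),
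\[f^*[\cG]=(\lambda_0f)^*[\cG]+((1-\lambda_0)f)^*[\cG]=0\quad\text{on }\Sigma.\qedhere\]
\end{proof}

\subsection{The universal spectral scheme}

Let $\cX/\Lambda$ and $r$ be as in Theorem \ref{main}. Let $A$ be the vector bundle over $\Spec\Lambda$ attached to the projective module $\bigoplus_{i=1}^rH^0(\cX,\Sym^i\Omega^1)$. Let $Y\subset T^*\cX\times_\Lambda A$ be defined by the universal equation $y^r+a_1y^{r-1}+\dots+a_r=0$. It is finite over $\cX\times_\Lambda A$. By flat base change $A(\cO_C)=A_r(\fX)$, and $\Sigma_a$ is the completion of the $\cO_C$-flat part of $Y_a$.

\begin{cor}\label{almostall}
Fix $N\ge1$. In either case of Theorem \ref{main}, excluding in the first case a finite set of primes that depends only on $\cX$, $r$ and $N$, the gerbe $\cG$ splits on $\Sigma_a\cup V(I^N)$ for every $a\in A_r(\fX)$.
\end{cor}
\begin{proof}
The scheme-theoretic union is finite over $\fX$ and flat over $\cO_C$. Note that the derived $p$-completion of a complex with torsion free $H^2$ again has torsion free $H^2$. Indeed, that group is an extension of the Tate module of $H^3$ by the completion of $H^2$.

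In the second case we may therefore apply Theorem \ref{split} with $\fY=\fT$.

In the first case, let $Y'\subset T^*\cX\times_\Lambda A$ be defined by the product of $I^N$ and the ideal of $Y$. It is proper over $A$. So $H^2(Y',\cO)$ is a finite module over the noetherian ring $\cO(A)$, and has finitely many associated primes. For almost all $p$, then, neither $H^2(Y',\cO)$ nor $\cO_{Y'}$ has $p$-torsion, and $p$ is unramified in $F$.

For such $p$ the map $\Lambda\to\cO_C$ lifts to $A_{\inf}/\xi^2$, so $\fX$ is liftable. Let $\fY$ be the $p$-adic completion of $Y'\otimes_\Lambda\cO_C$. Then $\RG(\fY,\cO)$ is the derived completion of $\RG(Y',\cO)\otimes_\Lambda\cO_C$, so $H^2(\fY,\cO)$ is torsion free. The point $a$ gives the required map $\Sigma_a\cup V(I^N)\to\fY$.
\end{proof}

Corollaries \ref{untwist} and \ref{almostall} give the equivalence of Theorem \ref{main}, with properties (1) and (2). Property (3) will hold for a suitable $N$ and a suitably normalised splitting.

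\section{Cohomological comparison}\label{S5}
\subsection{The local calculation}

For an admissible $M$, let $\mathrm K(M)$ be the Koszul complex of $\nabla_1,\dots,\nabla_d$ on $M$, placed in degrees $[0,d]$.

\begin{lem}\label{local}
The map $\RG(\Gamma,M)\to\RG(U_\proet,\cL(M))$ induces an isomorphism $\mathrm K(M)\simeq\Le_\pi\RG(U_\proet,\cL(M))$, natural in $M$.
\end{lem}
\begin{proof}
The source of the map is the Koszul complex of the $\pi\nabla_i$, and $\eta_\pi$ turns it into $\mathrm K(M)$. Since $\Le_\pi=\Le_{\pi/\varpi}\Le_\varpi$, it suffices to show that $\Le_\varpi$ turns the map into an isomorphism.

First let $M=R_1$. The cohomology of $\RG(\Gamma,R^\perp)$ is killed by $\varpi$. The map $\RG(\Gamma,R_\infty)\to\RG(U_\proet,\Op)$ is an almost isomorphism. The groups $H^j(\Gamma,R_\infty)$ are sums of copies of $R$ and of modules $R/(\zeta-1)$. So neither they nor their reductions modulo $\varpi$ have nonzero almost zero elements. Under this condition, $\Le_\varpi$ turns an almost isomorphism into an isomorphism \cite[Lem.~8.11]{BMS}.

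In general both complexes are derived $p$-complete, the second being almost isomorphic to $\RG(\Gamma,M\widehat\otimes R_\infty)$. Since $\Le$ preserves completeness, we may argue modulo $\varpi$. There $\Le_\varpi$ of a complex is its cohomology modulo $\varpi$ with the Bockstein differential \cite[Prop.~6.12, Lem.~6.19]{BMS}, which only involves the complex modulo $\varpi^2$.

Now $\Gamma$ acts trivially on $M/\varpi^2$, so $\cL(M)/\varpi^2=M\otimes_{R_1}(\Op/\varpi^2)$. By flatness, the map of Bockstein complexes for $M$ is obtained from the one for $R_1$ by applying $M\otimes_{R_1}-$. It is therefore a quasi-isomorphism.
\end{proof}

\begin{lem}\label{top}
Let $\cL\in\Rep(\fU)$, and let $\cP\in\Rep(B)$ be of rank one with $Z\to B$ flat. There is an isomorphism, independent of the chart and natural in $\cL$ and $(B,\cP)$,
\[\Le_\pi\RG(U_\proet,\cL\otimes\cP^{-1})\simeq\cF_\cL(\cP)\otimes_R\Omega^d_R[-d].\]
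\end{lem}
\begin{proof}
Let $\tau:B_1\to B$ be the coefficient of $1$ in the monomial basis. Composition with $\tau$ identifies $P^{-1}=\Hom_{B_1}(P,B_1)$ with $P^\vee$, and the action of $\gamma_i^{-1}$ with the right action of $\gamma_i$. Hence the image of $\nabla_i$ on $P^{-1}\otimes_{R_1}M$ is spanned by the elements $u\otimes\nabla_im-u\nabla_i\otimes m$. So
\[H^d\mathrm K(P^{-1}\otimes_{R_1}M)=P^\vee\otimes_DM=E_0.\]
Modulo $\pi$ this Koszul complex is a de Rham complex. By the Spencer resolution it computes $(P^\vee/\pi)\otimes^{\mathrm L}_{D/\pi}(M/\pi)[-d]$. As $P^\vee/\pi$ is flat over $D/\pi$, it is exact in degrees $<d$. By completeness the same holds before reduction.

It remains to describe the isomorphism intrinsically. Abbreviate $H^d\Le_\pi\RG(U_\proet,-)$ to $h$. The map \eqref{univ} gives
\[h(\cL\otimes\cP^{-1})\to h(\widehat{E_0})\leftarrow E_0\otimes_Rh(\Op).\]
In a chart, $\tau$ identifies the last two terms with $E_0$, and both arrows become the identity. Finally $h(\Op)=\Omega^d_R$ by \cite[Thm.~8.3]{BMS}.
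\end{proof}

\subsection{The twisted comparison}

\begin{thm}\label{coh}
For $\cL\in\Rep(\fX)$ there is a natural isomorphism
\[\Le_\pi\mathrm R\nu_*\cL\simeq\mathrm Li^*\cF_\cL\otimes\Omega^d_\fX[-d],\]
where $\mathrm Li^*$ is formed using the canonical splitting of $i^*\cG$.
\end{thm}
\begin{proof}
Cover $\fX$ by finitely many small opens $\fU_j$ with charts $\Box_j$. For a nonempty set $J$ of indices, let $\fU_J=\bigcap_{j\in J}\fU_j$. Let $g_J:\Spf B_J\to\fU_J$ be the fibre product of the $\Spf B_{\Box_j}$. It is a formal affine space with coordinates $x=(x_{j,l})$ and zero section $s_J$.

Let $\cP_J\in\Rep(B_J)$ be the tensor product of the objects $\cL(P_{\Box_j})$ of Example \ref{PBox}. Its Higgs field $f_J:\Spf B_J\to\fT$ is a product of \'etale maps followed by addition, so it is flat. We pull back twisted sheaves along $f_J$ using the splitting $\cP_J$. Setting variables equal to zero specialises $\cP_J$ to $\cP_{J'}$ for $J'\subset J$, and finally to $\Op$. Let $\mathrm{Kos}_J(-)$ denote the homological Koszul complex of the variables $x$.

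Choose Godement resolutions on $X_\proet$. They are functorial and preserve torsion freeness. Put
\[\mathcal C=\eta_\pi\nu_*\mathrm{God}(\cL),\qquad\mathcal C_J=\eta_\pi\nu_*\mathrm{God}(\cL\otimes\cP_J^{-1}).\]
Let $\mathcal Q\to\cF=\cF_\cL$ be a resolution by flat twisted $\cO_\fT$-modules. On $\fU_{J,\et}$ we have maps of complexes
\begin{gather*}
\mathcal C\leftarrow\mathrm{Kos}_J(\mathcal C_J)\leftarrow\mathrm{Kos}_J(\tau^{\le d}\mathcal C_J)\to\mathrm{Kos}_J(g_{J*}f_J^*\cF)\otimes\Omega^d[-d],\\
\mathrm{Kos}_J(g_{J*}f_J^*\cF)\to\mathrm{Kos}_J(s_J^{-1}f_J^*\cF)\leftarrow\mathrm{Kos}_J(s_J^{-1}f_J^*\mathcal Q)\to i^*\mathcal Q.
\end{gather*}
All six are quasi-isomorphisms, for the following reasons.
\begin{itemize}
\item By Lemma \ref{local}, the first is locally $\mathrm{Kos}_J(\mathrm K(P_J^{-1}\otimes M))\to\mathrm K(M)$. The module $P_J^{-1}\otimes M$ is projective over $B_J$, with quotient $M$ modulo $x$.
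\item The second and third are quasi-isomorphisms by Lemma \ref{top}.
\item For the fourth, the Koszul homology of $f_J^*\cF$ is coherent and supported on the zero section, and $g_{J*}$ is exact on coherent sheaves.
\item The fifth uses the flatness of $f_J$. The sixth uses the flatness of $\mathcal Q$.
\end{itemize}

These maps commute with the specialisations for $J'\subset J$. Extend by zero to $\fX$ and take the total complex over all nonempty $J$. This operation preserves quasi-isomorphisms. Applied to the restrictions of a complex on $\fX$, it gives the \v Cech resolution of that complex. We obtain $\mathcal C\simeq i^*\mathcal Q\otimes\Omega^d[-d]$, naturally in $\cL$. Comparing two covers with their union shows that the result does not depend on the cover.
\end{proof}

\subsection{Comparison with the Higgs complex}

Let $K$ be the Koszul resolution of $\cO_\fT/I$, with terms $\wedge^jT_\fX\otimes\cO_\fT$. For $N>d$, let $K^{(N)}$ be its quotient with terms $\wedge^jT_\fX\otimes\cO_\fT/I^{N-j}$. The part of $K$ of each positive total degree is exact, so $K^{(N)}$ also resolves $\cO_\fT/I$.

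Say that $\Sigma$ is \textbf{$N$-regular} if $K\otimes\cO_\Sigma\to K^{(N)}\otimes\cO_\Sigma$ is a quasi-isomorphism. The kernel of this map has terms $\wedge^jT_\fX\otimes I^{N-j}\cO_\Sigma$. So the condition says that the Koszul complex of the Rees algebra $\bigoplus_nI^n\cO_\Sigma$ is exact in total degree $N$.

\begin{prop}\label{hig}
Let $\Sigma$ be as in Corollary \ref{untwist}, and assume that it is $N$-regular. Let $\cP$ be a splitting of $\cG$ on $\Sigma\cup V(I^N)$ that restricts to the canonical splitting on the zero section. For $\cL$ supported on $\Sigma$ and $\cH=\cF_\cL(\cP)$, there is a natural isomorphism $\HIG(\cH,\theta)\simeq\Le_\pi\mathrm R\nu_*\cL$.
\end{prop}
\begin{proof}
Let $\cN$ be the twisted line bundle on $\Sigma\cup V(I^N)$ with $\cN(\cP)=\cO$. Then $\cF_\cL=\cH\otimes\cN$. Choose a resolution $\mathcal K\to K^{(N)}\otimes\cN^{-1}$ by flat, oppositely twisted $\cO_\fT$-modules. It resolves $\cN^{-1}/I$. By the normalisation of $\cP$, the complex $\mathcal K\otimes\cF_\cL$ represents $i_*\mathrm Li^*\cF_\cL$. Consider the maps of complexes of $\cO_\Sigma$-modules
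\[\mathcal K\otimes\cN|_\Sigma\to K^{(N)}\otimes\cO_\Sigma\leftarrow K\otimes\cO_\Sigma.\]
The right one is a quasi-isomorphism by hypothesis.

\'Etale locally, $\cP$ extends to a splitting on $\fT$. Using it, both maps represent the canonical map from the derived to the ordinary tensor product of $K^{(N)}$ and $\cO_\Sigma$. So the left one is a quasi-isomorphism as well.

The outer complexes are flat over $\cO_\Sigma$. Applying $-\otimes^{\mathrm L}_{\cO_\Sigma}\cH$ gives $i_*\mathrm Li^*\cF_\cL\simeq K\otimes\cH$. On $\fX$ we have $K\otimes\cH\otimes\Omega^d[-d]\cong\HIG(\cH,\theta)$, so Theorem \ref{coh} concludes the proof.
\end{proof}

\begin{lem}\label{regular}
Each $\Sigma_a$ is $N$-regular for all large $N$. In the first case of Theorem \ref{main}, the bound can be chosen independently of $p$, of the map $\Lambda\to\cO_C$ and of $a$.
\end{lem}
\begin{proof}
Over a small affine, the $p$-completed Rees algebra is a finite torsion free module over $R\langle\xi_1,\dots,\xi_d\rangle$, where $\xi_i$ acts as $\theta_i$ placed in degree one. So it is coherent, and its Koszul homology $H$ is a finite $R$-module. The homologies in the various total degrees are independent direct summands of $H$. As $H/\fm H$ is noetherian, almost all of them vanish by Nakayama's lemma.

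For the uniform bound, we prove the analogous statement for the flat parts of the $Y_a$, where $a$ runs over all points of $A$ with values in valuation rings. Completion then gives the lemma. By noetherian induction, we may replace $A$ by an integral closed subscheme and $Y$ by its pullback. We then need only treat those $a$ whose generic point lies in a dense open $A^\circ$ of our choice.

Choose $A^\circ$ so that $\cO_Y$ and $\mathrm{gr}_I\cO_Y$ are flat over it. There the Rees algebra $\cR=\bigoplus I^n\cO_Y$ is flat and commutes with base change. By \cite[I, Thm.~5.2.2]{RG} there is a blow-up $A'\to A$, centred outside $A^\circ$, over which the strict transform $\cR'$ is flat.

The point $a$ lifts to $A'$. The pullback $a^*\cR'$ is a torsion free quotient of $a^*\cR$ with the same generic fibre. So it is the Rees algebra of the flat part of $Y_a$.

The Koszul homology of $\cR'$ is a finite graded $\cR'$-module killed by $\cR'_{>0}$. It therefore vanishes in all large total degrees. In such a degree the Koszul complex is a bounded exact complex of $A'$-flat modules, so it stays exact after pullback along every $a$.
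\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $N$ by Lemma \ref{regular}. In the first case it depends only on $\cX$ and $r$, and we exclude the finitely many primes of Corollary \ref{almostall}. Then $\cG$ has a splitting $\cP$ on $\Sigma_a\cup V(I^N)$. On the zero section, $\cP$ differs from the canonical splitting by a line bundle on $\fX$. Twisting by its inverse, we may assume that they agree. Corollary \ref{untwist} now gives the equivalence with properties (1) and (2), and Proposition \ref{hig} gives (3).
\end{proof}

\end{document}
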